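\documentclass{llncs}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath}

\renewenvironment{proof}[1][Proof]{\begin{trivlist}
\item[\hskip \labelsep {\bfseries #1.}]}{\hfill \qed \end{trivlist}}

\newcommand{\ba}{\mathbf{a}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\Cut}{\mbox{\sc Cut}}

\begin{document}

\title{Subpolynomial approximation of length-bounded multi-cuts with almost exact lengths}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We give a deterministic polynomial-time bicriteria approximation for {\sc Minimum Length Bounded Multi-Cut} on arbitrary undirected graphs. The task is to delete a cheap set of edges or vertices so that each given pair of terminals ends up at least a prescribed distance apart. For every $\varepsilon>0$, our solution achieves a $1-\varepsilon$ fraction of every prescribed distance and costs at most $2^{O(\sqrt{\log n\log\log n})}/\varepsilon$ times the optimum. The number of terminals, the costs and the rational edge lengths are unrestricted. The previously published ratios are polynomial in $n$ even for one pair of terminals, and the flow relaxation has a polynomial gap even when this loss in length is allowed.

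We derive the same guarantee for metric repair on general graphs. We also explain what stands in the way of directed graphs, of a constant ratio, and of $\varepsilon=0$.

\medskip
\noindent{\bf Keywords:} length bounded cuts, multi-cuts, approximation algorithms, metric repair
\end{abstract}

\section{Introduction}

Cuts in undirected graphs are usually found through flows. One pair of terminals can be separated optimally~\cite{FF}, and any number of pairs within a logarithmic factor~\cite{GVY}. Much less is known when the terminals only have to be moved far apart, a question that goes back to Ad\'amek and Koubek~\cite{AK}.

\paragraph{Length bounded multi-cuts}
Let $G=(V,E)$ be a simple undirected graph on $n$ vertices with rational edge lengths $\ell\ge0$. Every vertex and every edge has a cost, which is a positive rational or $\infty$. Some pairs $s,t$ of distinct vertices are {\it terminal pairs}, and each has a rational bound $a_{s,t}>0$. A set $F\subseteq V\cup E$ is an {\it $\ba$-bounded multi-cut} if $\dist_{G-F}(s,t)\ge a_{s,t}$ for all terminal pairs. The distance is infinite if $s$ or $t$ is deleted. Infinite costs give the edge version, the vertex version and undeletable terminals as special cases.

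\medskip
\begin{tabular}{lp{9cm}}
PROBLEM: & {\sc Minimum Length Bounded Multi-Cut} (MLBMC)\\
{\it Instance}: & graph $G$, lengths $\ell$, costs $c$, terminal pairs with bounds $\ba$\\
Goal: & find an $\ba$-bounded multi-cut of minimum cost
\end{tabular}
\medskip

\noindent We denote the minimum cost by $\OPT$ and assume that it is finite. With unit lengths, unit costs and one pair with bound $L+1$, this is the classical $L$-bounded cut problem.

Baier et al.~\cite{Baier} approximated the $L$-bounded cut within $O(\min\{L,n^{2/3}\})$ for edges and $O(\min\{L,\sqrt n\})$ for vertices, and gave matching gaps for the flow relaxation. Chlamt\'a\v c and Kolman~\cite{CKo} improved the constant in front of $L$. Lee~\cite{Lee} proved that, under the Unique Games Conjecture, no constant ratio is possible even if the distance may be missed by a constant factor. Kolman~\cite{Kolman} lists narrowing the gap between the upper and lower bounds as an open problem. To our knowledge the literature contains no subpolynomial ratio for general graphs, even for one pair and with a constant loss in length.

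Exact algorithms need small parameters. Golovach and Thilikos~\cite{GT} parameterize by $L$ and the size of the cut. Dvo\v r\'ak and Knop~\cite{DK}, whose formulation of MLBMC is our starting point, solve it in FPT time in the tree-width, the largest bound and the number of terminals. Their method needs integral lengths. They also show that one pair is already $\mathsf{W}[1]$-hard for path-width, a result strengthened by Bentert, Heeger and Knop~\cite{BHK}. Further structural algorithms for many pairs are due to Etgar, Gilbert and Tucker-Foltz~\cite{EGT}.

\paragraph{Our Contribution}
We show that once an arbitrarily small fraction of the length is given up, a subpolynomial ratio is possible on all graphs and for any number of terminals.

\begin{theorem}\label{thm:main}
There is a deterministic polynomial-time algorithm that, given an instance of MLBMC and a rational $\varepsilon\in(0,1)$, finds a set $F$ of cost at most
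\[
\frac{2^{O(\sqrt{\log n\log\log n})}}{\varepsilon}\cdot\OPT
\]
such that $\dist_{G-F}(s,t)\ge(1-\varepsilon)\,a_{s,t}$ for every terminal pair.
\end{theorem}

For instance, $\varepsilon=2^{-\sqrt{\log n}}$ gives cost $n^{o(1)}\cdot\OPT$ and a $1-o(1)$ fraction of every bound. The ratio does not depend on the magnitudes of the lengths, bounds or costs.

\paragraph{Metric repair}
Let $\kappa\ge1$. A graph with positive edge lengths is {\it $\kappa$-consistent} if $\dist(u,v)\ge\ell(uv)/\kappa$ for every edge $uv$. For $\kappa=1$ this says that the lengths extend to a metric. {\it Metric repair} asks for a cheapest set of edges whose removal leaves a $1$-consistent graph; the removed edges can then be given corrected lengths. An $O(\log n)$-approximation is known for complete graphs with unit costs~\cite{CFLM}. On general graphs the problem contains both multi-cut and $L$-bounded cut, and the ratios of Fan et al.~\cite{Fan} are polynomial in the worst case.

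\begin{corollary}\label{cor:repair}
Suppose that removing edges of total cost $B$ makes $G$ $\kappa$-consistent. Given $G$, $\kappa$ and $\varepsilon$, one can find in polynomial time edges of cost at most $2^{O(\sqrt{\log n\log\log n})}B/\varepsilon$ whose removal makes $G$ $\frac{\kappa}{1-\varepsilon}$-consistent.
\end{corollary}

\begin{proof}
Give the vertices of $G$ infinite cost. For every edge $e=uv$, attach to $u$ a new vertex $p_e$ of cost $c_e$ by an edge of length $0$ and infinite cost. Let $p_e,v$ be a terminal pair with bound $\ell(e)/\kappa$. If $G-X$ is $\kappa$-consistent, then $X\cup\{p_e\colon e\in X\}$ meets all bounds, so $\OPT\le2B$. Apply Theorem~\ref{thm:main} and remove every edge $e$ for which $e$ or $p_e$ was deleted. The ends of each remaining edge $e$ are at distance at least $(1-\varepsilon)\ell(e)/\kappa$.
\end{proof}

\paragraph{Flows versus distances}
The flow relaxation asks for weights that sum to at least $1$ on every path that is too short. It cannot give Theorem~\ref{thm:main}, as an example in the style of~\cite{Baier} shows. Take an $s$--$t$ path with $b$ edges of length and cost $1$, give every edge an undeletable bypass of length $4$, and set $a_{s,t}=3b$. The weight $3/b$ on the short edges is feasible and costs $3$. But even distance $2b$ needs $b/3$ deletions.

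The relaxation fails because it ignores how long the detour around a deleted element is. We therefore use a linear program that describes, for every pair of vertices, the distribution of their distance after the deletion. A path that is too short then has an expected {\it excess}: its ends are further apart than the path is long. If the excess comes from short detours, a much shorter subpath has a proportional excess, and we recurse on the length. If it comes from long detours, the path must cross a thin region that we can choose in advance for all such paths. We then recurse inside this region, with a much smaller excess but the same length. Each step loses only a logarithmic factor.

\section{Preliminaries}\label{sec:prelim}

In this section we fix notation, define the solutions of our relaxation and recall the region growing argument.

From now on {\it only vertices are deleted}. This loses no generality: subdivide every edge into two halves and move its cost to the middle vertex. The number of vertices is at most squared, which does not affect Theorem~\ref{thm:main}. We assume $n\ge4$. Logarithms are binary, and $\Lambda=\lceil\log(n+1)\rceil$. Paths are simple, and a single vertex is a path of length $0$.

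For $W>0$ let $[y]_W=\min\{\max\{y,0\},W\}$. This function is non-decreasing in $y$, and for all reals $y,y'$ and all $A>0$,
\begin{align}
[y+y']_W&\le[y]_W+[y']_W, \label{eq:sub}\\
[y]_W&\le[y]_A+[y-A]_W. \label{eq:split}
\end{align}

\paragraph{Local metrics}
We use locally consistent distributions, in the manner of Sherali and Adams~\cite{SA}.

\begin{definition}[Local metric]
Let $U$ be a positive integer. A {\em local metric} $d$ of range $U$ assigns to every set $T\subseteq V$ with $|T|\le3$ a probability distribution on the pseudometrics on $T$ with values in $\{0,\dots,U\}$. For $T'\subseteq T$, the distribution for $T'$ must be the restriction of the distribution for $T$.
\end{definition}

Thus every $d(u,v)$ is a random variable with a well-defined distribution. For any three vertices, the three distances have a joint distribution in which the triangle inequality always holds. In particular $\EE\,d$ is a pseudometric on $V$. The local metrics form a polytope with $O(n^3U^3)$ variables and constraints.

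\begin{definition}[Fractional cut]\label{def:frac}
Let the edge lengths be positive integers. A {\em fractional cut} of range $U$ consists of a local metric $d$ of range $U$ and numbers $x_v\in\{0\}\cup[1/n,1]$, with $x_v=0$ whenever $c_v=\infty$, such that
\[
\Pr[\,d(u,v)>\ell(uv)\,]\le x_u+x_v\qquad\text{for every edge }uv.
\]
The {\em volume} of $S\subseteq V$ is $\vol(S)=\sum_{v\in S,\ x_v>0}c_vx_v$.
\end{definition}

\paragraph{Region growing}
The following counting argument is standard~\cite{LR,GVY}.

\begin{lemma}\label{lem:grow}
Let $B_0\subseteq\dots\subseteq B_\tau\subseteq V$, where $\tau\ge\Lambda$ and $\vol(B_\tau)\le Y$. Then some $i<\tau$ satisfies
\[
\vol(B_{i+1}\setminus B_i)\le\frac{\Lambda}{\tau}\Bigl(\vol(B_i)+\frac Yn\Bigr).
\]
\end{lemma}

\begin{proof}
This is trivial for $Y=0$. Otherwise, if no $i$ works, each step multiplies $\vol(B_i)+Y/n$ by more than $1+\Lambda/\tau\ge2^{\Lambda/\tau}$. The total growth exceeds $2^\Lambda\ge n+1$, although the quantity stays between $Y/n$ and $(n+1)Y/n$.
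\end{proof}

\section{Excess of a path}\label{sec:excess}

In this section and the next one, the lengths are positive integers and $(x,d)$ is a fixed fractional cut of range $U\ge n$.

\begin{definition}[Excess]
For a path $P$ with ends $u,v$ and for $W>0$, the {\em excess of $P$ truncated at $W$} is
\[
\ex_W(P)=\EE\,[\,d(u,v)-\ell(P)\,]_W.
\]
\end{definition}

The triangle inequalities pass from the local metric to the excess, whatever the truncation.

\begin{lemma}\label{lem:excess}
Let $W>0$.
\begin{enumerate}
\item If $P$ is the concatenation of paths $P_1,\dots,P_r$, then $\ex_W(P)\le\sum_j\ex_W(P_j)$.
\item A single vertex has excess $0$, and an edge $uv$ has $\ex_W(uv)\le W(x_u+x_v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first claim it suffices to take $r=2$. Let $P_1$ join $u$ to $v$ and let $P_2$ join $v$ to $w$. In the distribution for $\{u,v,w\}$ we always have
\[
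d(u,w)-\ell(P)\le\bigl(d(u,v)-\ell(P_1)\bigr)+\bigl(d(v,w)-\ell(P_2)\bigr).
\]
Apply monotonicity and~\eqref{eq:sub}, and take expectations. The second claim follows from $d(u,u)=0$ and Definition~\ref{def:frac}.
\end{proof}

\section{Multi-cut at a single scale}\label{sec:single}

In this section we show that the expected distances of a fractional cut can all be enforced at once, up to a small additive error.

\begin{theorem}\label{thm:single}
Let $(x,d)$ be a fractional cut of range $U\ge n$, let $S\subseteq V$ and let $\delta\in(0,1]$ be rational. In polynomial time one can find $F\subseteq S$ with
\[
c(F)\le\alpha\cdot\frac{\vol(S)}{\delta},\qquad\text{where }\alpha=2^{O(\sqrt{\log U\log\log n})},
\]
such that every path $P$ in $G[S\setminus F]$, with ends $u$ and $v$, satisfies
\[
\EE\,d(u,v)\le\ell(P)+\delta U.
\]
\end{theorem}

Let $K$ be the least power of two with
\[
K\ge\max\bigl\{16\Lambda,\ 2^{\sqrt{\log U\log\Lambda}}\bigr\}.
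\]

\begin{definition}[Stretched path]
Let $h,\delta>0$. A path $P$ is {\em $(h,\delta)$-stretched} if
\[
\ell(P)\le h\qquad\text{and}\qquad\ex_{K^2h}(P)>\delta h.
\]
It has {\em short detours} if $\ex_{Kh}(P)>\delta h/2$, and {\em long detours} otherwise. A vertex $v$ is {\em $\delta$-light} if $x_v<\delta/(4K^3)$.
\end{definition}

We want to hit all stretched paths. We can afford to delete the vertices that are not light. The stretched paths that remain are handled by two recursive calls, one for each kind of detour.

\subsection{Detour Lemmas}

\begin{lemma}[Short Detours]\label{lem:short}
Let $P$ be an $(h,\delta)$-stretched path with short detours whose vertices are all $\delta$-light. Then $P$ has an $(h/K,\delta/4)$-stretched subpath.
\end{lemma}

\begin{proof}
Starting from one end of $P$, take the longest initial subpath of length at most $h/K$, skip the next edge, and repeat. A subpath together with the edge skipped after it is longer than $h/K$. Hence fewer than $K$ edges are skipped, and there are at most $K$ subpaths.

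By Lemma~\ref{lem:excess}, a skipped edge has $\ex_{Kh}\le Kh\cdot\delta/(2K^3)$, so together these edges contribute at most $\delta h/(2K)\le\delta h/4$. By the same lemma, the values of $\ex_{Kh}$ on the subpaths sum to more than $\delta h/4$. One of them therefore exceeds $(\delta/4)(h/K)$. Since $Kh=K^2(h/K)$, this subpath is $(h/K,\delta/4)$-stretched.
\end{proof}

The next lemma is the key step. It uses a metric in which the length of a stretched path counts for only $1/K$, while long detours still put its ends at distance $1$. Mixing two notions of length in one metric is an idea used by Haeupler, Hershkowitz and Zuzic~\cite{HHZ} for hop-constrained embeddings. Here the two notions are length and excess.

\begin{lemma}[Long Detours]\label{lem:long}
Let $S$ be a set of $\delta$-light vertices and let $h>0$. In polynomial time one can find $R\subseteq S$ with
\[
\vol(R)\le\frac{32\Lambda}{K}\vol(S)
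\]
such that every $(h,\delta)$-stretched path in $G[S]$ with long detours has an $(h,\delta/K)$-stretched subpath in $G[R]$.
\end{lemma}

\begin{proof}
Put $W=K^2h$ and define
\[
D(u,v)=\min_{j\in\{0,1,2,\dots\}}\Bigl(\frac{j}{Kh}+\frac{2}{\delta h}\,\EE\,[\,d(u,v)-j\,]_W\Bigr).
\]
The minimum is attained at some $j\le U$, so $D$ can be computed. It is symmetric and $D(u,u)=0$. If $j$ and $j'$ attain $D(u,v)$ and $D(v,w)$, then using $j+j'$ for the pair $u,w$ and applying~\eqref{eq:sub} gives $D(u,w)\le D(u,v)+D(v,w)$. So $D$ is a pseudometric.

\medskip\noindent{\it Three estimates.}
Let $P$ be an $(h,\delta)$-stretched path in $G[S]$ with long detours, and let $u,v$ be its ends. For a subpath $Q$ of $P$ with ends $q,q'$, the choice $j=\ell(Q)\le h$ gives
\begin{equation}\label{eq:upper}
D(q,q')\le\frac1K+\frac{2}{\delta h}\ex_W(Q).
\end{equation}
An edge of $P$ has light ends, so its excess is at most $W\delta/(2K^3)=\delta h/(2K)$. Hence
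\begin{equation}\label{eq:edge}
D(q,q')\le 2/K\qquad\text{for every edge $qq'$ of $P$}.
\end{equation}
Next, apply~\eqref{eq:split} with $y=d(u,v)-\ell(P)$ and $A=Kh$. For every $j<Kh$ we get
\[
\EE\,[\,d(u,v)-j\,]_W\ge\EE\,[\,y-Kh\,]_W\ge\ex_W(P)-\ex_{Kh}(P)>\frac{\delta h}{2}.
\]
For $j\ge Kh$, the first term in the definition of $D$ is at least $1$. Therefore
\begin{equation}\label{eq:far}
D(u,v)\ge1.
\end{equation}

\medskip\noindent{\it The set $R$.}
Let $\tau=K/16\ge\Lambda$. Start with $Z=S$ and $R=\emptyset$. While $Z$ is non-empty, pick $z\in Z$ and let
\[
B_i=\{w\in Z\colon D(z,w)\le7i/K\},\qquad i=0,\dots,\tau.
\]
Choose $i<\tau$ by Lemma~\ref{lem:grow} with $Y=\vol(S)$. Add $B_{i+1}\setminus B_i$ to $R$ and remove $B_i$ from $Z$. The removed sets are disjoint and non-empty, so there are at most $n$ rounds and
\[
\vol(R)\le\frac{16\Lambda}{K}\Bigl(\vol(S)+n\cdot\frac{\vol(S)}{n}\Bigr)=\frac{32\Lambda}{K}\vol(S).
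\]

\medskip\noindent{\it Every path $P$ as above crosses $R$.}
Consider the first round in which a vertex $w$ of $P$ is removed. At the start of this round the whole of $P$ lies in $Z$. By~\eqref{eq:far}, one end of $P$ is at $D$-distance at least $1/2>7\tau/K$ from $z$, so it is outside $B_{i+1}$. Walk along $P$ from $w\in B_i$ towards this end. Let $p'$ be the first vertex outside $B_{i+1}$, and let $p$ be the last vertex of $B_i$ before $p'$. Since $p'\in Z$, we have $D(z,p')>7(i+1)/K$, and so $D(p,p')>7/K$.

By~\eqref{eq:edge}, $p$ and $p'$ are not consecutive on $P$. The vertices strictly between them form a path $Q$ in $B_{i+1}\setminus B_i\subseteq R$. Again by~\eqref{eq:edge}, the ends of $Q$ are at $D$-distance more than $3/K$. Now~\eqref{eq:upper} gives $\ex_W(Q)>\delta h/K$, so $Q$ is $(h,\delta/K)$-stretched.
\end{proof}

\subsection{The recursion}

The procedure $\Cut(S,h,\delta)$ works as follows.
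\begin{enumerate}
\item If $h<1$, return $\emptyset$.
\item Let $H$ be the set of vertices of $S$ that are not $\delta$-light. If $\delta\le1/n$, return $H$.
\item Let $R$ be the set given by Lemma~\ref{lem:long} for $S\setminus H$, $h$ and $\delta$.
\item Return $H\cup\Cut(S\setminus H,\,h/K,\,\delta/4)\cup\Cut(R,\,h,\,\delta/K)$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:single}]
Let $F=\Cut(S,U,\delta)$ and $k=\lfloor\log U/\log K\rfloor+1$, so that $K^k>U\ge n$. After $k$ nested calls of the first kind we have $h<1$, and after $k$ of the second kind we have $\delta<1/n$. The recursion therefore has depth at most $2k$. It makes fewer than $2^{2k+1}=O(U)$ calls, so the running time is polynomial.

\medskip\noindent{\it Correctness.}
We show, by induction from the leaves, that every call $\Cut(S,h,\delta)$ hits all $(h,\delta)$-stretched paths in $G[S]$. If $h<1$, a path of length at most $h$ is a single vertex and is not stretched. If $\delta\le1/n$, every light vertex has $x_v<1/n$ and hence $x_v=0$. By Lemma~\ref{lem:excess}, all paths avoiding $H$ then have excess $0$. In the remaining case, a stretched path avoiding $H$ is hit by the first recursive call if it has short detours (Lemma~\ref{lem:short}), and by the second if it has long detours (Lemma~\ref{lem:long}).

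Now let $P$ be a path in $G[S\setminus F]$ with ends $u,v$. If $\ell(P)>U$, the claimed inequality is trivial. Otherwise $\ex_{K^2U}(P)\le\delta U$, because $P$ is not $(U,\delta)$-stretched. Since $d(u,v)\le U$, the truncation from above has no effect, and $\EE\,d(u,v)-\ell(P)\le\delta U$.

\medskip\noindent{\it Cost.}
Let the {\it load} of a call $\Cut(S,h,\delta)$ be $\vol(S)/\delta$. The cost of its set $H$ is at most $4K^3$ times the load. The first recursive call has at most $4$ times the load, and by Lemma~\ref{lem:long} the second has at most $32\Lambda$ times the load. So the total load grows by a factor of at most $36\Lambda$ per level, and
\[
c(F)\le4K^3\sum_{i=0}^{2k}(36\Lambda)^i\,\frac{\vol(S)}{\delta}\le8K^3(36\Lambda)^{2k}\,\frac{\vol(S)}{\delta}.
\]
By the choice of $K$, both $\log K$ and $k\log(36\Lambda)$ are $O(\sqrt{\log U\log\log n})$.
\end{proof}

The final balance between a logarithmic loss per level and the number of levels is the same as in the low-stretch trees of Alon, Karp, Peleg and West~\cite{AKPW}.

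\section{Multi-cut with arbitrary lengths}\label{sec:general}

In this section we prove Theorem~\ref{thm:main}. We group the terminal pairs by the magnitude of their bounds and apply Theorem~\ref{thm:single} to each group. There may be polynomially many groups, so we must also arrange that each vertex takes part in only a few of them.

Put $\eta=\varepsilon/16$, and let $U$ be the least power of two with $U\ge n/\eta$. The {\it scale} of a terminal pair is the number $\lambda=2^i$, $i\in\mathbb{Z}$, with $\lambda/2<a_{s,t}\le\lambda$. For every scale that occurs, define positive integer lengths
\[
\ell^\lambda(e)=\lfloor\ell(e)U/\lambda\rfloor+1.
\]
A path $P$ has fewer than $n\le\eta U$ edges, so
\begin{equation}\label{eq:round}
\ell(P)\,U/\lambda\le\ell^\lambda(P)\le\ell(P)\,U/\lambda+\eta U.
\end{equation}

\subsection{The linear program}

Let $\gamma$ be a finite vertex cost, meant as a guess of the largest cost in an optimal solution. The program $\mathrm{LP}(\gamma)$ has variables $x_v$ and, for every scale $\lambda$, a local metric $d^\lambda$ of range $U$. It minimizes $\sum_{v\colon c_v\le\gamma}c_vx_v$ subject to
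\begin{align*}
x_v&=0 &&\text{if }c_v>\gamma,\\
1/n\le x_v&\le1 &&\text{if }c_v\le\gamma,\\
\Pr[\,d^\lambda(u,v)>\ell^\lambda(uv)\,]&\le x_u+x_v &&\text{for every edge $uv$ and scale $\lambda$},\\
\EE\,d^\lambda(s,t)&\ge a_{s,t}\,U/\lambda &&\text{for every pair $s,t$ of scale $\lambda$}.
\end{align*}
In a feasible solution, each $(x,d^\lambda)$ is a fractional cut for the lengths $\ell^\lambda$, and the objective equals $\vol(V)$.

\begin{lemma}\label{lem:lp}
If $X\neq\emptyset$ is an optimal multi-cut and $\gamma=\max_{v\in X}c_v$, then $\mathrm{LP}(\gamma)$ has value at most $2\,\OPT$.
\end{lemma}

\begin{proof}
Set $x_v=1$ on $X$, and give every other $x_v$ its least allowed value. The objective is at most $\OPT+\gamma\le2\,\OPT$. Remove all edges incident with $X$, and let $d^\lambda$ be, with probability one, the $\ell^\lambda$-distance in the remaining graph, capped at $U$. An edge with $d^\lambda(u,v)>\ell^\lambda(uv)$ has an end in $X$. The constraints for the terminal pairs follow from~\eqref{eq:round} and $a_{s,t}\le\lambda$.
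\end{proof}

\subsection{Separating the scales}

Fix a feasible solution of $\mathrm{LP}(\gamma)$. For $\mu>0$, let $G_\mu$ be the spanning subgraph of $G$ formed by the edges with $\ell(e)<\mu$. For a path $P$, let $x(P)$ be the sum of $x_v$ over its vertices.

The next lemma decomposes all the graphs $G_\mu$ at once. Its proof is the known method of maintaining a low-diameter decomposition under edge deletions by carving out the smaller side, see e.g.~\cite{CZ}.

\begin{lemma}\label{lem:static}
In polynomial time one can find a set $F_0$ of cost $O(\log^2n)\vol(V)/\eta$ with the following properties.
\begin{enumerate}
\item Every vertex $v\notin F_0$ has $x_v\le\eta/3$.
\item For every $\mu>0$, any two vertices in the same component of $G_\mu-F_0$ are joined in $G_\mu$ by a path $P$ with $x(P)\le\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $F_0=\{v\colon x_v>\eta/3\}$, which costs at most $3\vol(V)/\eta$. Go through the at most $|E|+1$ distinct graphs $G_\mu$ from the largest to the smallest. For each of them, repeat the step below as long as some component $C$ of $G_\mu-F_0$ has vertices $z,z'$ that are not joined in $C$ by a path with $x(P)\le\eta$. When this stops, the second property holds for $\mu$, and later additions to $F_0$ preserve it.

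For $v\in C$, let $p(v)$ be the minimum of $x(P)-x_v$ over the $z$--$v$ paths $P$ in $C$. Define $p'$ in the same way for $z'$. No vertex has both $p(v)\le\eta/3$ and $p'(v)\le\eta/3$, since that would give a $z$--$z'$ path with $x(P)\le\eta$. By symmetry, assume that at most $|C|/2$ vertices have $p(v)\le\eta/3$.

Let $r=\eta/(3\Lambda)$ and $B_i=\{v\in C\colon p(v)\le ir\}$. Lemma~\ref{lem:grow} with $\tau=\Lambda$ gives $i<\Lambda$ such that $\vol(B_{i+1})\le2\vol(B_i)+\vol(V)/n$. For $\theta\in[ir,(i+1)r)$ put
\[
Z_\theta=\{v\in C\colon p(v)\le\theta<p(v)+x_v\}\subseteq B_{i+1}.
\]
The average of $c(Z_\theta)$ over $\theta$ is at most $\vol(B_{i+1})/r$. There are $O(n)$ distinct sets $Z_\theta$, and we add a cheapest one to $F_0$. We pay for it by charging $(2\vol(\{v\})+\vol(V)/n)/r$ to each $v\in B_i$. This suffices because $B_i$ contains $z$.

If $p(u)\le\theta$ and $u\notin Z_\theta$, then every neighbour $v$ of $u$ in $C$ has $p(v)\le\theta$. Hence each charged vertex is either deleted or now lies in a component with at most $|C|/2$ vertices. Components only shrink during the whole process, so each vertex is charged at most $1+\log n$ times. This bounds the number of steps by $n(1+\log n)$ and their total cost by $3(1+\log n)\vol(V)/r$.
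\end{proof}

Let $\lambda$ be a scale. Every component $C$ of $G_\lambda-F_0$ is partitioned into components of $G_{\lambda/U}-F_0$. Choose one with the most vertices and call it the {\it core} of $C$. Let $S_\lambda$ consist of the vertices that lie neither in $F_0$ nor in one of these cores. At scale $\lambda$ a core behaves almost like a single point, so we will delete vertices only from $S_\lambda$.

\begin{lemma}\label{lem:few}
Every vertex belongs to $S_\lambda$ for at most $\log U\cdot\log n$ scales $\lambda$.
\end{lemma}

\begin{proof}
For $v\notin F_0$, let $m(\mu)$ be the size of the component of $v$ in $G_\mu-F_0$. This function is non-decreasing and takes values between $1$ and $n$. If $v\in S_\lambda$, then $m(\lambda)\ge2m(\lambda/U)$. This can happen at most $\log n$ times in each residue class of $\log\lambda$ modulo $\log U$.
\end{proof}

\subsection{Proof of the main theorem}

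\begin{proof}[Proof of Theorem~\ref{thm:main}]
If the empty set meets all bounds, we return it. If $\varepsilon\le1/n$, we use the algorithm of Bar-Yehuda and Even~\cite{BE}. While some terminal pair is joined by a path that is too short, it subtracts the least residual cost on the path from all vertices of the path, and deletes those that reach zero. The subtracted amounts sum to at most $\OPT$, and each is paid at most $n$ times. This meets the bounds exactly at cost at most $n\cdot\OPT\le\OPT/\varepsilon$.

So let $\varepsilon>1/n$. Then $U\le32n^2$, and $\mathrm{LP}(\gamma)$ has polynomial size. For every finite vertex cost $\gamma$ for which the program is feasible, we compute an optimal solution and the set $F_0$ of Lemma~\ref{lem:static}. For each scale $\lambda$, let $F_\lambda$ be the set that Theorem~\ref{thm:single} gives for the lengths $\ell^\lambda$, the fractional cut $(x,d^\lambda)$, the set $S_\lambda$ and $\delta=\eta$. Put
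\[
F=F_0\cup\bigcup_\lambda F_\lambda.
\]
We return the cheapest $F$ over all $\gamma$.

\medskip\noindent{\it Cost.}
By Theorem~\ref{thm:single} and Lemmas~\ref{lem:static} and~\ref{lem:few},
\[
c(F)\le\bigl(O(\log^2n)+\alpha\log U\log n\bigr)\frac{\vol(V)}{\eta}.
\]
For the right $\gamma$, Lemma~\ref{lem:lp} gives $\vol(V)\le2\,\OPT$. Since $\log U=O(\log n)$, this is the claimed bound.

\medskip\noindent{\it Distances.}
This part holds for every feasible $\gamma$. Let $s,t$ be a pair of scale $\lambda$, and let $P$ be an $s$--$t$ path in $G-F$. We may assume $\ell(P)<\lambda$. Then $P$ lies in one component $C$ of $G_\lambda-F_0$. Write $\rho=\EE\,d^\lambda$. This is a pseudometric, and every edge $qq'$ satisfies
\begin{equation}\label{eq:rho}
\rho(q,q')\le\ell^\lambda(qq')+U(x_q+x_{q'}).
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
\rho(s,t)\le\ell^\lambda(P)+7\eta U.
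\end{equation}

If $P$ avoids the core of $C$, it lies in $S_\lambda\setminus F_\lambda$ and Theorem~\ref{thm:single} gives the claim. Otherwise let $u$ and $v$ be the first and the last vertex of $P$ in the core. If $u\neq s$, the vertices before $u$ form a path in $S_\lambda\setminus F_\lambda$. Apply Theorem~\ref{thm:single} to this path and~\eqref{eq:rho} to the edge entering $u$, whose ends have $x$-values at most $\eta/3$. Writing $P_{su}$ for the part of $P$ from $s$ to $u$, we get
\[
\rho(s,u)\le\ell^\lambda(P_{su})+2\eta U,
\]
which also holds if $u=s$. In the same way, $\rho(v,t)\le\ell^\lambda(P_{vt})+2\eta U$.

By Lemma~\ref{lem:static}, $u$ and $v$ are joined in $G_{\lambda/U}$ by a path $Q$ with $x(Q)\le\eta$. All edges of $Q$ have $\ell^\lambda$-length $1$, so summing~\eqref{eq:rho} along $Q$ gives $\rho(u,v)\le n+2\eta U\le3\eta U$. The three bounds add up to~\eqref{eq:claim}.

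The last constraint of the linear program, together with~\eqref{eq:claim} and~\eqref{eq:round}, yields
\[
a_{s,t}\,U/\lambda\le\rho(s,t)\le\ell(P)\,U/\lambda+8\eta U.
\]
As $\lambda<2a_{s,t}$, we conclude that $\ell(P)\ge a_{s,t}-8\eta\lambda\ge(1-\varepsilon)\,a_{s,t}$.
\end{proof}

\section{Hardness of stronger guarantees}\label{sec:hard}

Theorem~\ref{thm:main} has three limitations: the ratio is not constant, the graph is undirected, and the bounds are met only approximately. In this section we relate each of them to known results.

\paragraph{The ratio}
By Lee's theorem~\cite{Lee}, under the Unique Games Conjecture it is $\mathsf{NP}$-hard to achieve a constant ratio for any fixed $\varepsilon<1$. This holds already for one pair, and for both edge and vertex deletion.

\paragraph{Directed graphs}
In a directed graph with unit lengths, distance at least $n$ means that there is no path. With all bounds equal to $2n$ and $\varepsilon=1/2$, a directed version of Theorem~\ref{thm:main} would therefore approximate {\sc Directed Multicut} within $2^{O(\sqrt{\log n\log\log n})}$. Chuzhoy and Khanna~\cite{CKh} proved that this problem is hard to approximate within $2^{\Omega(\log^{1-\beta}n)}$ for every fixed $\beta>0$, unless $\mathsf{NP}\subseteq\mathsf{ZPP}$. So under this assumption the theorem does not extend to directed graphs.

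\paragraph{Exact bounds}
Exact lengths can simulate directions.

\begin{proposition}
{\sc Directed Multicut} on acyclic graphs reduces to undirected MLBMC with the same feasible solutions and the same costs.
\end{proposition}

\begin{proof}
Number the vertices $1,\dots,n$ in a topological order, and replace every arc from $i$ to $j$ by an edge of length $j-i$. Pairs with $s>t$ are already separated. For a pair with $s<t$ set $a_{s,t}=t-s+1$. An $s$--$t$ path that follows all arcs forwards has length $t-s$. Any other $s$--$t$ path has length at least $t-s+2$. Hence the bound is met exactly when no directed $s$--$t$ path remains.
\end{proof}

We know of only polynomial approximation ratios for {\sc Directed Multicut}, also on acyclic graphs. A subpolynomial ratio for MLBMC with exact bounds would have to improve on them.

\section{Conclusions}

Length bounded multi-cuts in undirected graphs can be approximated within $n^{o(1)}$ in cost and $1-o(1)$ in length. No restriction on the tree-width, the number of terminals or the lengths is needed.

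We do not know whether the ratio in Theorem~\ref{thm:main} can be made polynomial in $\log n$ and $1/\varepsilon$. Our recursion loses in two places: region growing costs a logarithmic factor at each level, and the two kinds of detours are paid for separately. Removing only the first loss would give $2^{O(\sqrt{\log n})}/\varepsilon$, so a polylogarithmic ratio by this method would require avoiding both.

\end{document}
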